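\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\bits}{\mathrm{bits}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mloga}{\textsc{MLogA}}

\title{Return of the LP:\\ A Constant Factor for Minimum Logarithmic Arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
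\maketitle

\begin{abstract}
The minimum logarithmic arrangement problem asks for a numbering $\sigma$ of a graph's vertices that minimizes the total number of bits in the differences $|\sigma(u)-\sigma(v)|$ across the edges. It was introduced in 2009 as a model of graph compression. We give a deterministic polynomial-time constant-factor approximation for every edge-weighted graph. The best previous ratio we know of is logarithmic in the treewidth, which in the worst case is the $O(\log n)$ achieved by an arbitrary numbering.

The algorithm rests on a partitioning theorem. If deleting edges of weight $B$ can break a graph into pieces of size $k$, then we can efficiently break it into pieces of size $O(k^{2+\eta})$ by deleting weight $O(B/\eta)$. This also gives a constant-factor approximation for Dasgupta's hierarchical clustering objective with logarithmic cost. We use only linear programs. Their analysis resembles the geometrically weighted sums of local inequalities with which O'Donnell and Schramm showed that Sherali--Adams can certify eigenvalue bounds.
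\end{abstract}

\section{Introduction}

The space needed to store a large graph depends on how its vertices are numbered. An edge can be recorded as the difference between the numbers of its endpoints, and small differences take few bits. Finding the best numbering is the \emph{minimum logarithmic arrangement} problem (\mloga): given an $n$-vertex graph $G=(V,E)$ with edge weights $w$, find a bijection $\sigma:V\to\{1,\dots,n\}$ that minimizes
\[
    \cost(\sigma)=\sum_{uv\in E} w_{uv}\cdot\bits\bigl(|\sigma(u)-\sigma(v)|\bigr),
    \qquad \bits(d)=1+\lfloor \log_2 d\rfloor .
\]
Chierichetti et al.~\cite{CKL09} introduced the problem in their study of social network compression.\footnote{We use the bit-counting form of the objective, as in~\cite{MP22}. It is also written with $\log_2 d$ in place of $\bits(d)$. On unweighted simple graphs with at least $2n$ edges, the two forms agree within a factor of $3$, since fewer than $n$ edges can have length~$1$.} It and its variants have led to successful heuristics~\cite{ST11,DKK16}, but little has been proved about approximating it. Every edge takes between $1$ and $1+\log_2 n$ bits, so every numbering is an $O(\log n)$-approximation. Mestre and Pupyrev~\cite{MP22} gave the first nontrivial guarantee, a ratio of $O(\log t)$ on graphs of treewidth~$t$. We know of no published $o(\log n)$ ratio for general graphs.

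The difficulty is one of graph partitioning. Let $\OPT_k$ be the least weight of edges cut by a partition of $V$ into parts of at most $k$ vertices. The optimal value of \mloga{} turns out to be within a constant factor of
\begin{equation}\label{eq:scales}
    \OPT_1+\OPT_2+\OPT_4+\OPT_8+\cdots .
\end{equation}
Two families of algorithms are available for the terms of this sum.

\paragraph{Metric relaxations.}
One can solve a linear or semidefinite program for a metric that spreads the vertices apart, and then round the metric to a partition. With parts of size $O(k)$, this approximates $\OPT_k$ within $O(\log n)$~\cite{ENRS99}, $O(\log k)$~\cite{Lee17}, or $O(\sqrt{\log n\log(n/k)})$~\cite{KNS09}. For most terms of~\eqref{eq:scales}, both $k$ and $n/k$ are polynomially large. There all three bounds are $\Theta(\log n)$.

\paragraph{Random walks.}
One can instead allow the sets to grow polynomially. If some set has volume $k$ and conductance $\phi$, then random walks find a set of volume $O(k^{1+\eta})$ and conductance $O(\sqrt{\phi/\eta})$~\cite{KL12,OT12}. Polynomial growth suits our objective, because it changes a logarithm by a constant factor. The square root is a real obstacle, however. A sum of $\log n$ terms equal to $1/\log n$ is $1$, while the sum of their square roots is $\sqrt{\log n}$.

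\paragraph{Is a growing loss unavoidable?}
Related problems suggest that it might be. Under the Small-Set Expansion Hypothesis, neither balanced separator nor minimum \emph{linear} arrangement has a constant-factor approximation~\cite{RST12}. Recent preprints give further constant-factor hardness results for sparsest cut and for layout problems~\cite{OAI26,Bon26}.

We show that the logarithmic objective behaves differently.

\subsection{Our results}

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time $187$-approximation algorithm for \mloga{} on graphs with arbitrary nonnegative edge weights.
\end{theorem}

We have not tried to optimize the constant.

\subsubsection{Partitioning into small pieces}

The main step is to approximate $\OPT_k$ within a constant factor, using parts of size polynomial in~$k$.

\begin{theorem}[Simplified version of Theorem~\ref{thm:partition}]\label{thm:partition-intro}
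Fix $0<\eta\le 1$. Given a weighted graph and an integer $k\geq 1$, one can find in polynomial time
\begin{enumerate}
\item a partition with parts of size $O(k^{2+\eta})$ that cuts weight $O(1/\eta)\cdot\OPT_k$;
\item a partition with parts of size $(2k/\eta)^{O(1/\eta)}$ that cuts weight at most $(2+\eta)\cdot\OPT_k$.
\end{enumerate}
\end{theorem}

Here $k$ is part of the input. The ratios do not depend on $n$, on $k$, or on the fraction of edges that the optimum cuts. Proposition~\ref{prop:lb} shows that the exponent $2$ is a true threshold for the linear program we use.

\subsubsection{Hierarchical clustering}

Dasgupta~\cite{Das16} proposed scoring a hierarchical clustering by charging each edge $f(x)$ times its weight, where $x$ is the size of the smallest cluster containing the edge. His main choice was $f(x)=x$, and $f(x)=\ln(1+x)$ was among the alternatives he suggested. The known approximation ratios for these objectives grow with $n$~\cite{Das16,RP16,CC17}. For $f(x)=x$, the Small-Set Expansion Hypothesis rules out a constant~\cite{RP16,CC17}.

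\begin{theorem}[Special case of Theorem~\ref{thm:dasgupta}]
Dasgupta's objective with $f(x)=\ln(1+x)$ has a deterministic polynomial-time $180$-approximation algorithm.
\end{theorem}

Our algorithm never looks at the cost function. It outputs one hierarchy and one numbering, and these are constant-factor approximations for every cost that changes by at most a constant factor when its argument is squared (Section~\ref{sec:general}).

\subsection{Prior work}

A related line of work begins with O'Donnell and Schramm~\cite{OS19}. They proved that $n^{\alpha}$ rounds of the Sherali--Adams hierarchy certify a maximum cut near $1/2$ in graphs whose nontrivial eigenvalues are small enough in terms of $\alpha$. Hopkins, Schramm and Trevisan~\cite{HST20} extended this to worst-case approximation, and asked whether subexponential linear programs can certify expansion without losing a logarithm. Neither paper treats layout problems or partitions with bounded parts.

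Trading a polynomial in the size of a set for a logarithm in its expansion is also central to~\cite{ABS10,KL12,OT12}, where it comes with the square root of Cheeger's inequality. For a single set whose size may grow by only a constant factor, see~\cite{BFK14,ALLS24}. Flow-based clustering algorithms can avoid the square root when they are given a set that overlaps the target well, or when the target is well connected inside~\cite{AL08,OZ14,WFH17}. We cannot assume either here.

Several of our ingredients are standard. A flow certifies that a set has no sparser subset; this underlies the cut improvement method of Lang and Rao~\cite{LR04}. Feige, Karpinski and Langberg~\cite{FKL02} strengthened a relaxation with constraints that only optimal solutions need satisfy. Testing an inequality against a power of its own solution is Moser's device from elliptic equations~\cite{Mos60}. To pass from single sets to partitions we follow the plan of Bansal et al.~\cite{BFK14}, with a multiplicative-weights covering as in Young~\cite{You95} and a rounding as in Kleinberg and Tardos~\cite{KT02}. We merge the scales by a doubling argument familiar from incremental approximation~\cite{LNRW10}.

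\subsection{Techniques}

The key idea of~\cite{OS19} is that local constraints limit the \emph{rate} at which pseudo-correlation can decay. They arrange vertices in layers around a root, in a tree they call a spider, and give layer $t$ a weight exponential in~$t$. When their local inequalities are added with these weights, the intermediate distances cancel. Three terms are left: one for the diagonal, one for the edges, and one for distant pairs. The last is negligible because the walk spreads out faster than the correlation can decay. The method pays a polynomial, in the number of rounds, and in return it loses no logarithm in the value.

Our argument has a similar shape, and pays a polynomial in the size of the parts. We cannot use their theorem. Its local inequalities are squares, so it certifies an eigenvalue bound, and converting that into a sparse cut would bring back the square root. We need local inequalities that measure cuts directly.

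Suppose we seek a set $S$ of at most $k$ vertices with the least possible ratio $\lambda$ of boundary to size. Fix a root $r\in S$, and let $x_v$ be the pseudo-probability that $v$ lies in $S$ together with~$r$. No subset of $S$ has a better ratio. It follows that every boundary edge can send its weight as flow into $S$, within the edge capacities, with each vertex absorbing at most~$\lambda$. Linearizing flow conservation at a vertex gives one inequality for the star around that vertex.

For example, take a graph made of layers, where the size of layer $t$ and the edge weight between layers $t$ and $t+1$ are both about $(1+h)^t$, with $h$ small. Let $\lambda=0$ and $x_v=\theta^t$ on layer $t$, and suppose that each edge carries outward a fraction $\zeta\in[-1,1]$ of the flow it is allowed. The star inequality becomes
\[
    1-\theta\ \le\ \zeta\Bigl(\theta-\frac1{1+h}\Bigr),
    \qquad\text{which forces}\qquad (1+h)\,\theta\ \ge\ 1+\frac h2 .
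\]
So the total of $x$ over a layer grows roughly like the square root of the layer's size, or faster. Since $\sum_v x_v\le k$, the graph cannot keep expanding much beyond $k^2$ vertices.

In a general graph we let the solution define the layers: layer $t$ consists of the vertices with $x_v\approx 2^{-t}$. We weight the star inequality at $v$ by $x_v^s$ for a fixed $s<1$, so the weights are again geometric in~$t$. The flow terms then cancel up to an error that the cut terms absorb. What remains compares a term for the root, a term for the edges, and a term for the distant layers, and the last is negligible once $x_v\ll k^{-1/s}$. The argument works with arbitrary prices on the vertices, and this lets us assemble the sets it finds into a partition.

\subsection*{Organization}
Section~\ref{sec:prelims} fixes notation and defines the linear program. Section~\ref{sec:main} proves the partitioning theorem and Theorem~\ref{thm:main}. Section~\ref{sec:lb} gives the lower bound for the linear program. Section~\ref{sec:general} treats other cost functions.

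\section{Setup and preliminaries}\label{sec:prelims}

Throughout, $G=(V,E)$ is an undirected graph with $n$ vertices, at least one edge, and no loops. Its edge weights $w_{uv}$ are positive integers written in binary; rational weights can be scaled. We write $a_+=\max(a,0)$.

\subsection{Partitions, hierarchies and numberings}

\begin{definition}
For disjoint $A,B\subseteq V$, let $w(A,B)$ be the weight of the edges between them, and let $\partial(A)=w(A,V\setminus A)$. For a partition $\cP$ of $V$, let $w(\cP)$ be the weight of the edges joining different parts. Thus $\OPT_k$ is the minimum of $w(\cP)$ over partitions with parts of size at most~$k$. We write $w\{\cdots\}$ for the weight of the edges that satisfy a stated condition.
\end{definition}

\begin{definition}
A \emph{hierarchy} $\cH$ is a family of subsets of $V$, called \emph{clusters}, in which any two are nested or disjoint, and which includes $V$ and all singletons. For an edge $e$, let $\size_{\cH}(e)$ be the size of the smallest cluster containing both endpoints. For a numbering $\sigma$, let $\len_\sigma(uv)=|\sigma(u)-\sigma(v)|$.
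\end{definition}

\begin{fact}\label{fact:blocks}
For every numbering $\sigma$ and integer $k\ge1$, we have $\OPT_k\le\sum_{e} w_e\min(1,\len_\sigma(e)/k)$.
\end{fact}
\begin{proof}
Split the integers into intervals of $k$ consecutive numbers, with a uniformly random offset. An edge of length $d$ is cut with probability $\min(1,d/k)$.
\end{proof}

\subsection{Prices}

\begin{definition}
A \emph{price vector} $\pi$ assigns a nonnegative rational $\pi_v$ to each vertex, not all zero. We write $\pi(A)=\sum_{v\in A}\pi_v$ and
\[
    \Phi_k(\pi)=\min\Bigl\{\frac{\partial(S)}{\pi(S)}\ :\ |S|\le k,\ \pi(S)>0\Bigr\}.
\]
\end{definition}

\begin{fact}\label{fact:average}
For every price vector, $\Phi_k(\pi)\le 2\,\OPT_k/\pi(V)$.
\end{fact}
\begin{proof}
Each part $S$ of an optimal partition satisfies $\partial(S)\ge\Phi_k(\pi)\,\pi(S)$. Sum this over the parts.
\end{proof}

\subsection{The linear program}

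\begin{definition}\label{def:lp}
Fix $k$ and $\pi$. For a root $r$ with $\pi_r>0$ and a number $\lambda\ge0$, the system $\LP(r,\lambda)$ has a variable $x_v\in[0,1]$ for each vertex and variables $z_{uv}=-z_{vu}$ for each edge. Its constraints are
\begin{align}
    &x_r=1,\qquad \sum_v x_v\le k,\qquad \sum_v\pi_vx_v\le k\pi_r, \label{eq:size}\\
    &|z_{uv}|\le\min(x_u,x_v) &&\text{for all } uv\in E, \label{eq:cap}\\
    &\sum_{v:\,uv\in E} w_{uv}\bigl((x_u-x_v)_+-z_{uv}\bigr)\le\lambda\pi_ux_u &&\text{for all } u\in V. \label{eq:star}
\end{align}
We call \eqref{eq:star} the \emph{star inequality} at $u$.
\end{definition}

Replacing each $(x_u-x_v)_+$ by a new variable that is at least $0$ and at least $x_u-x_v$ turns this system into a linear program of polynomial size.

\section{Partitions from star inequalities}\label{sec:main}

We first use the linear program to find one small set whose boundary is cheap relative to its price. We then vary the prices to cover the graph evenly with such sets, and turn the cover into a partition.

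The weighted sum of star inequalities gives the following theorem, whose proof we defer to Section~\ref{sec:technical}.

\begin{theorem}\label{thm:technical}
Let $(x,z)$ be feasible for $\LP(r,\lambda)$, and let $s,\tau\in(0,1)$. Let $h$ be the least value of $\partial(A_t)/\pi(A_t)$ over the level sets $A_t=\{v:x_v>t\}$ with $\tau\le t<1$. Then
\[
    (1-k\tau^s)\,h\ \le\ \frac{1+s}{1-s}\,\lambda .
\]
\end{theorem}

To apply it we need a feasible solution. An arbitrary sparse set need not provide one, but an optimal set does.

\begin{lemma}\label{lem:feasible}
If $\lambda\ge\Phi_k(\pi)$, then $\LP(r,\lambda)$ is feasible for some root $r$.
\end{lemma}
\begin{proof}
Let $S$ attain $\Phi=\Phi_k(\pi)$. For every $T\subseteq S$,
\[
    \partial(S)-w(T,V\setminus S)+w(T,S\setminus T)=\partial(S\setminus T)\ge\Phi\,\pi(S\setminus T).
\]
The inequality follows from the definition of $\Phi$ if $\pi(S\setminus T)>0$, and is trivial otherwise. Since $\partial(S)=\Phi\,\pi(S)$ and $\Phi\le\lambda$, we get
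\begin{equation}\label{eq:trace}
    w(T,V\setminus S)\le w(T,S\setminus T)+\lambda\,\pi(T).
\end{equation}

Form a network on $S$ with an added source and sink. Each $u\in S$ has an arc from the source with capacity $w(\{u\},V\setminus S)$, and an arc to the sink with capacity $\lambda\pi_u$. Each edge $uv$ inside $S$ has capacity $w_{uv}$ in both directions. The cut that places $T$ on the side of the source has capacity
\[
    w(S\setminus T,V\setminus S)+w(T,S\setminus T)+\lambda\,\pi(T),
\]
which is at least $\partial(S)$ by~\eqref{eq:trace}. So a maximum flow saturates all arcs from the source.

Let $x$ be the indicator of $S$, and let $r$ be a vertex of largest price in~$S$. For an edge inside $S$, let $w_{uv}z_{uv}$ be the net flow from $u$ to $v$. On all other edges let $z_{uv}=0$. Constraints \eqref{eq:size} and~\eqref{eq:cap} hold. For $u\in S$, the left side of~\eqref{eq:star} equals the flow from $u$ to the sink, which is at most $\lambda\pi_u$. For $u\notin S$, both sides are zero.
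\end{proof}

Fix rational constants $\gamma>2$ and $\delta,\eps\in(0,1)$, and put
\[
    K=\frac{k^{\gamma}}{\delta^{\gamma-1}},\qquad \rho=\frac{1+\eps}{1-\delta}\cdot\frac{\gamma}{\gamma-2}.
\]

\begin{corollary}\label{cor:oracle}
Given $G$, $k$ and $\pi$, one can find in polynomial time a set $A$ with $|A|\le K$, $\pi(A)>0$ and $\partial(A)\le\rho\,\Phi_k(\pi)\,\pi(A)$.
\end{corollary}
\begin{proof}
The weights are integers, so by Fact~\ref{fact:average} the number $\Phi_k(\pi)\,\pi(V)$ is either $0$ or in $[1,2w(E)]$. Try $\lambda=0$, and try $\lambda=(1+\eps)^j/\pi(V)$ for each integer $0\le j\le\lceil\log_{1+\eps}(2w(E))\rceil$. For each such $\lambda$ and each root $r$, solve $\LP(r,\lambda)$. Whenever a solution $x$ is found, list those of its nonempty level sets that have at most $K$ vertices. There are at most $n$ of them, and all contain~$r$. Return the listed set that minimizes $\partial(A)/\pi(A)$.

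One of the values tried satisfies $\Phi_k(\pi)\le\lambda\le(1+\eps)\Phi_k(\pi)$. By Lemma~\ref{lem:feasible}, some root is feasible for it. Apply Theorem~\ref{thm:technical} to the solution found there, with $s=1/(\gamma-1)$ and $\tau=(\delta/k)^{\gamma-1}$. Then $k\tau^s=\delta$ and $\frac{1+s}{1-s}=\frac{\gamma}{\gamma-2}$, so some $A_t$ with $\tau\le t<1$ has ratio at most $\rho\,\Phi_k(\pi)$. By~\eqref{eq:size} it has at most $k/\tau=K$ vertices, so it was listed.
\end{proof}

We also need a deterministic way to turn a cover into a partition.

\begin{lemma}\label{lem:round}
Let $B_1,\dots,B_J\subseteq V$ be a list of sets, with repetitions allowed, that covers every vertex at least $N\ge 1$ times. In polynomial time one can find a partition $\cP$ such that each part lies in some $B_j$ and $w(\cP)\le\frac1N\sum_j\partial(B_j)$.
\end{lemma}
\begin{proof}
For an edge $e$, let $a_e$ count the sets containing exactly one endpoint, and let $b_e\ge N$ count the sets containing at least one. Put $p_e=a_e/b_e$, so that $\sum_e w_ep_e\le\frac1N\sum_j\partial(B_j)$.

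Let $U$ be the set of vertices not yet assigned to a part, initially $V$. While $U\neq\emptyset$, compute
\[
    D_j=w(U\cap B_j,\,U\setminus B_j)-\sum_{e\subseteq U,\ e\cap B_j\ne\emptyset}w_ep_e .
\]
We have $\sum_jD_j=\sum_{e\subseteq U}w_e(a_e-b_ep_e)=0$. Sets disjoint from $U$ have $D_j=0$, and some set meets~$U$. Hence some $B_j$ that meets $U$ has $D_j\le0$. Make $U\cap B_j$ a part, and remove it from~$U$.

Now add up the chosen values $D_j$. Their first terms sum to $w(\cP)$. Each edge appears in a second term exactly once, in the step that first removes one of its endpoints. Therefore $w(\cP)\le\sum_ew_ep_e$.
\end{proof}

Here is the partitioning theorem in full.

\begin{theorem}\label{thm:partition}
Fix rationals $\gamma>2$ and $\delta,\eps\in(0,1)$. There is a deterministic polynomial-time algorithm that, given $G$ and $k$, finds a partition $\cP$ with parts of size at most $k^\gamma/\delta^{\gamma-1}$ and
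\[
    w(\cP)\ \le\ \frac{(1+\eps)^3}{1-\delta}\cdot\frac{2\gamma}{\gamma-2}\cdot\OPT_k .
\]
\end{theorem}

The first item of Theorem~\ref{thm:partition-intro} follows by taking $\gamma\in[2+\eta/2,\,2+\eta]$ and $\delta=\eps=1/2$. The second follows by taking $1/\gamma$, $\delta$ and $\eps$ to be small multiples of~$\eta$. For the applications we take $\gamma=4$, $\delta=1/2$ and $\eps=1/25$, and use $8\cdot1.04^3<9$.

\begin{corollary}\label{cor:partition}
In polynomial time one can find a partition with parts of size at most $8k^4$ that cuts weight at most $9\,\OPT_k$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Let $N=\lceil(1+\ln n)/\eps^2\rceil$. We build a list of sets. Let $c_v$ be the number of sets chosen so far that contain $v$, and define
\[
    \pi_v=\begin{cases}(1+\eps)^{-c_v}&\text{if } c_v<N,\\ 0&\text{otherwise.}\end{cases}
\]
While some price is positive, append the set that Corollary~\ref{cor:oracle} returns for the current prices. That set contains a vertex of positive price. So the process stops after $J\le nN$ steps, with every vertex covered at least $N$ times. The prices have polynomial bit length throughout.

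Let $B_j$ be the $j$th set. Let $\Pi_j$ be the total price just before it is chosen, and let $q_j\le1$ be the fraction of this price that lies in~$B_j$. Corollary~\ref{cor:oracle} and Fact~\ref{fact:average} give
\[
    \partial(B_j)\le2\rho\,q_j\,\OPT_k .
\]
Choosing $B_j$ shrinks each price in it by a factor of at least $1+\eps$, so
\[
    \Pi_{j+1}\le\Bigl(1-\frac{\eps q_j}{1+\eps}\Bigr)\Pi_j\le\exp\Bigl(-\frac{\eps q_j}{1+\eps}\Bigr)\Pi_j .
\]
Also $\Pi_1=n$ and $\Pi_J\ge(1+\eps)^{-N}\ge e^{-\eps N}$. Bounding the last step by $q_J\le1$, we obtain
\[
    \sum_{j=1}^Jq_j\ \le\ 1+\frac{1+\eps}{\eps}(\ln n+\eps N)\ \le\ \frac{1+\eps}{\eps}(1+\ln n+\eps N)\ \le\ (1+\eps)^2N .
\]
Lemma~\ref{lem:round} now gives a partition with parts of size at most $K$ and $w(\cP)\le2\rho(1+\eps)^2\,\OPT_k$, which is the stated bound.
\end{proof}

\subsection{Minimum logarithmic arrangement}\label{sec:mloga}

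The partitions for different values of $k$ need not be nested. We can make them so at the cost of another factor of~$4$.

\begin{theorem}\label{thm:hierarchy}
In deterministic polynomial time one can find a hierarchy $\cH$ and a numbering $\sigma$ such that, for every integer $k\ge1$,
\[
    w\{\len_\sigma\ge8k^4\}\ \le\ w\{\size_{\cH}>8k^4\}\ \le\ 36\,\OPT_k .
\]
\end{theorem}
\begin{proof}
For $1\le k\le n$, let $\cP_k$ be the partition from Corollary~\ref{cor:partition}. Since $\OPT_n=0$, we have $w(\cP_n)=0$. Set $k_1=1$. As long as $w(\cP_{k_i})>0$, let $k_{i+1}$ be the least $k>k_i$ with $w(\cP_k)\le\frac12w(\cP_{k_i})$. The sequence ends at some $k_m$ with $w(\cP_{k_m})=0$.

Let $\cQ_i$ be the common refinement of $\cP_{k_i},\cP_{k_{i+1}},\dots,\cP_{k_m}$. Its parts have size at most $8k_i^4$, and
\[
    w(\cQ_i)\le\sum_{j\ge i}w(\cP_{k_j})\le2\,w(\cP_{k_i}).
\]
Each $\cQ_i$ refines $\cQ_{i+1}$. So the parts of all the $\cQ_i$, together with $V$ and the singletons, form a hierarchy~$\cH$.

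Given $k$, take the largest $i$ with $k_i\le k$. Every edge with $\size_{\cH}>8k^4$ is cut by~$\cQ_i$. If $i=m$, then $w(\cQ_i)=0$. Otherwise $k_i\le k<k_{i+1}$, so $w(\cP_k)\ge\frac12w(\cP_{k_i})$, and therefore $w(\cQ_i)\le4\,w(\cP_k)\le36\,\OPT_k$.

Finally, number the vertices by a depth-first traversal of $\cH$. Every cluster becomes an interval, so $\len_\sigma(e)<\size_{\cH}(e)$ for every edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Output the numbering $\sigma$ of Theorem~\ref{thm:hierarchy}. Since $\bits(d)$ counts the integers $j\ge0$ with $2^j\le d$,
\[
    \cost(\sigma)=\sum_{j\ge0}w\{\len_\sigma\ge2^j\}.
\]
The terms with $j\le6$ contribute at most $7\,w(E)$. For each $i\ge1$, the four terms with $4i+3\le j\le4i+6$ have $2^j\ge8(2^i)^4$. Hence
\begin{equation}\label{eq:upper}
    \cost(\sigma)\le7\,w(E)+144\sum_{i\ge1}\OPT_{2^i}.
\end{equation}

Let $\sigma^*$ be an optimal numbering. If $d$ is a positive integer with $\bits(d)=\ell$, then
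\[
    \sum_{i\ge1}\min\Bigl(1,\frac d{2^i}\Bigr)=\ell-1+\frac{d}{2^{\ell-1}}\le\frac54\,\ell .
\]
Indeed, the middle expression is at most $1$, $\frac52$, $\frac{15}4$ for $\ell=1,2,3$, and is less than $\ell+1$ for $\ell\ge4$. By Fact~\ref{fact:blocks}, it follows that $\sum_{i\ge1}\OPT_{2^i}\le\frac54\cost(\sigma^*)$. Also $w(E)\le\cost(\sigma^*)$. Substituting both bounds into~\eqref{eq:upper} gives $\cost(\sigma)\le187\,\cost(\sigma^*)$.
\end{proof}

\subsection{The weighted sum of star inequalities}\label{sec:technical}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Multiply the star inequality at $u$ by $x_u^s$, and sum over $u$. The right side becomes $\lambda M$, where
\[
    M=\sum_u\pi_ux_u^{1+s}\ \ge\ \pi_r\ >\ 0 .
\]
On the left side, consider an edge $uv$ with $x_u=a\ge b=x_v$. Since $z_{vu}=-z_{uv}$, the edge contributes $w_{uv}$ times
\[
    (a-b)\,a^s-z_{uv}(a^s-b^s)\ \ge\ (a-b)\,a^s-b\,(a^s-b^s)\ =\ a^{1+s}-2a^sb+b^{1+s},
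\]
where we used~\eqref{eq:cap}. The weighted AM--GM inequality gives $a^sb\le\frac{s}{1+s}a^{1+s}+\frac1{1+s}b^{1+s}$. So the last expression is at least $\frac{1-s}{1+s}(a^{1+s}-b^{1+s})$, and we conclude that
\begin{equation}\label{eq:tv}
    \sum_{uv\in E}w_{uv}\,\bigl|x_u^{1+s}-x_v^{1+s}\bigr|\ \le\ \frac{1+s}{1-s}\,\lambda M .
\end{equation}

Next we bound the left side of~\eqref{eq:tv} from below. Let $d\mu(t)=(1+s)\,t^s\,dt$. An edge is cut by $A_t$ exactly when $t$ lies between the values of its endpoints, so
\begin{align*}
    \sum_{uv\in E}w_{uv}\,\bigl|x_u^{1+s}-x_v^{1+s}\bigr|
    =\int_0^1\partial(A_t)\,d\mu(t)
    &\ge h\int_\tau^1\pi(A_t)\,d\mu(t)\\
    &=h\Bigl(M-\sum_v\pi_v\min(x_v,\tau)^{1+s}\Bigr).
\end{align*}
The subtracted sum accounts for the distant layers. By~\eqref{eq:size},
\[
    \sum_v\pi_v\min(x_v,\tau)^{1+s}\ \le\ \tau^s\sum_v\pi_vx_v\ \le\ k\tau^s\pi_r\ \le\ k\tau^sM .
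\]
Thus the left side of~\eqref{eq:tv} is at least $(1-k\tau^s)\,hM$. Dividing by $M$ completes the proof.
\end{proof}

\section{Lower bounds}\label{sec:lb}

For every $\gamma>2$, Theorem~\ref{thm:technical} rounds a solution of $\LP(r,\lambda)$ to a set of size $O(k^\gamma)$ with ratio $O(\lambda)$. The layered example from the introduction shows that no rounding can do this with $\gamma<2$. This is a statement about our linear program; it does not rule out other algorithms.

\begin{proposition}\label{prop:lb}
For every $1<\gamma<2$ and every integer $C\ge1$, there are a weighted graph, prices $\pi$, a root $r$, and numbers $k$ and $\lambda>0$ with the following properties. The system $\LP(r,\lambda)$ is feasible, and every set $A$ with $|A|\le k^\gamma$ has $\partial(A)\ge C\lambda\,\pi(A)$.
\end{proposition}
\begin{proof}
Since $\gamma<2$, there is a rational $h\in(0,1]$ with $(1+h/2)^\gamma<1+h$. Let $\lambda=h/(2C)$ and $W_t=(1+h)^t$, and let $T$ be a large integer.

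The graph has layers $L_0,\dots,L_T$. Layer $L_t$ has total price $W_t$ for $t<T$, and $L_T$ has total price $W_T/\lambda$. The number of vertices in a layer is the ceiling of its total price, and these vertices share the price equally. Thus $L_0$ is a single vertex $r$ with $\pi_r=1$, and no price exceeds~$1$. Join $L_t$ to $L_{t+1}$ by a complete bipartite graph of total weight $W_t$, spread evenly. Put a clique on $L_T$ in which every edge has weight $\pi(V)$. (Scaling all weights and prices by a common factor makes the weights integers and affects neither claim.)

Let $\theta=\frac{2+h}{2+2h}$, so that $2\theta-1=\frac1{1+h}$. Set $x_v=\theta^t$ on $L_t$. Set $z_{uv}=\theta^{t+1}$ for $u\in L_t$ and $v\in L_{t+1}$, and set $z=0$ on the clique. Then~\eqref{eq:cap} holds. By symmetry, it is enough to check~\eqref{eq:star} summed over each layer~$L_t$. For $t<T$, the edges to the next layer contribute
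\[
    W_t(\theta^t-2\theta^{t+1})=-\frac{W_t\theta^t}{1+h}.
\]
For $t>0$, the edges to the previous layer contribute $W_{t-1}\theta^t=W_t\theta^t/(1+h)$. So the left side is at most $0$ when $t<T$. When $t=T$ it is at most $W_T\theta^T$, which equals the right side.

Take $k=\lceil\sum_vx_v\rceil$, so that~\eqref{eq:size} holds. Since $W_t\theta^t=(1+h/2)^t$, we have $k=O_{h,C}\bigl((1+h/2)^T\bigr)$. On the other hand $|L_T|\ge(1+h)^T$. Hence $k^\gamma<|L_T|$ when $T$ is large enough.

Now let $|A|\le k^\gamma$. If $A$ meets $L_T$, then it cuts an edge of the clique, and $\partial(A)\ge\pi(V)\ge\pi(A)$. Otherwise, orient the edges between layers away from the root. At every $v\notin L_T$, the outgoing weight exceeds the incoming weight by at least $\frac h{1+h}\pi_v$. Summing over $A$ gives $\partial(A)\ge\frac h{1+h}\pi(A)$. In both cases $\partial(A)\ge\frac h2\pi(A)=C\lambda\,\pi(A)$.
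\end{proof}

\section{Approximation for any slowly growing cost}\label{sec:general}

In this section $\cH$ and $\sigma$ are the hierarchy and the numbering from Theorem~\ref{thm:hierarchy}, and $f$ is a nonnegative nondecreasing function on the positive integers.

\subsection{Hierarchies}

Dasgupta's objective is $\cost_f(\cH)=\sum_ew_e\,f(\size_{\cH}(e))$. If a binary tree is required, we may add clusters to $\cH$ until it is binary, since this cannot increase the cost.

\begin{theorem}\label{thm:dasgupta}
Suppose that $f(8x^4)\le Cf(x)$ for all $x\ge2$. Then $\cost_f(\cH)\le36\,C\cdot\cost_f(\cH^*)$ for every hierarchy $\cH^*$. For $f(x)=\ln(1+x)$ one may take $C=5$.
\end{theorem}
\begin{proof}
We claim that, for every integer $t\ge0$,
\begin{equation}\label{eq:dominate}
    w\{\size_{\cH}>t\}\le36\,w\{8\,\size_{\cH^*}^4>t\}.
\end{equation}
For $t<8$ the right side is $36\,w(E)$. Otherwise, let $k\ge1$ be the largest integer with $8k^4\le t$. The left side is at most $36\,\OPT_k$, and the right side equals $36\,w\{\size_{\cH^*}>k\}$. Among the clusters of $\cH^*$ of size at most $k$, the maximal ones partition $V$, and this partition cuts only edges with $\size_{\cH^*}>k$. This proves~\eqref{eq:dominate}.

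The function $f$ is a nonnegative combination of the indicators of $\{x>t\}$ for $t=0,1,2,\dots$. So \eqref{eq:dominate} gives
\[
    \cost_f(\cH)\le36\sum_ew_e\,f\bigl(8\,\size_{\cH^*}(e)^4\bigr)\le36\,C\cdot\cost_f(\cH^*).
\]
For the last assertion, note that $(1+x)^5\ge1+x^4(x+5+10/x)\ge1+8x^4$.
\end{proof}

\subsection{Numberings}

\begin{theorem}\label{thm:numberings}
Suppose that $C\ge 1$ and $f(2x^2)\le Cf(x)$ for all $x\ge1$. Then for every numbering~$\sigma^*$,
\[
    \sum_ew_e\,f(\len_\sigma(e))\le O_C(1)\cdot\sum_ew_e\,f(\len_{\sigma^*}(e)).
\]
\end{theorem}
\begin{proof}
Let $a_0=1$ and $a_{i+1}=2a_i^2$, so that $a_{i+2}=8a_i^4$. Put $\Delta_i=f(a_{i+3})-f(a_{i+2})\ge0$. For every $d\ge1$,
\[
    f(d)\le f(a_2)+\sum_{i\ge0:\ a_{i+2}\le d}\Delta_i .
\]
Theorem~\ref{thm:hierarchy} and Fact~\ref{fact:blocks} therefore give
\begin{align*}
    \sum_ew_e\,f(\len_\sigma(e))
    &\le f(a_2)\,w(E)+36\sum_{i\ge0}\Delta_i\,\OPT_{a_i}\\
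    &\le\sum_ew_e\Bigl(f(a_2)+36\sum_{i\ge0}\Delta_i\min\bigl(1,\len_{\sigma^*}(e)/a_i\bigr)\Bigr).
\end{align*}
Fix an edge, write $d=\len_{\sigma^*}(e)$, and choose $m$ with $a_m\le d<a_{m+1}$. First, $f(a_2)\le C^2f(d)$. Second, the terms of the inner sum with $i\le m+1$ add up to at most $f(a_{m+4})\le C^4f(d)$. Third, for $i\ge m+2$ we have $\Delta_i\le C^{i+3}f(d)$ and $d/a_i\le1/(2a_{i-1})$. The series $\sum_{i\ge1}C^{i+3}/a_{i-1}$ converges, because $a_i$ grows doubly exponentially. So the edge contributes $O_C(1)\cdot w_ef(d)$.
\end{proof}

\end{document}
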